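# On the Level of Distribution of Primes in Number Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the primes of an arbitrary number field have level of distribution $5/8$ with respect to triply well-factorable weights. This passes the square-root barrier in the theorems of Huxley and Hinz, and equals the best exponent known over $\mathbb Q$.

## 1. Introduction

### 1.1. Backgrounds

By the Bombieri–Vinogradov theorem,
$$\sum_{q\le Q,\ (q,a)=1}\lambda(q)\Big(\psi(X;q,a)-\frac X{\varphi(q)}\Big)\ll\frac X{(\log X)^A}$$
for all bounded weights $\lambda$ when $Q\le X^{1/2-\varepsilon}$. A direct use of the Generalized Riemann Hypothesis gives the same range.

For fixed $a$ and well-factorable $\lambda$, Fouvry and Iwaniec [FI] raised the exponent $1/2$ to $9/17$, and Bombieri, Friedlander, and Iwaniec [BFI] raised it to $4/7$. For triply well-factorable weights, Maynard [Ma] obtained $3/5$, Lichtman [Li] $66/107$, and Pascadi [Pa1] $5/8$. These works rest on the spectral large sieve of Deshouillers and Iwaniec [DI]. The last also needs two large sieve inequalities for exceptional eigenvalues, due to Pascadi and Watt.

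Over number fields, Huxley [Hu2] proved a Bombieri–Vinogradov theorem for ray classes with exponent $1/2$. Hinz [Hi] treated prime elements in boxes, with exponent $1/2$ for totally real fields and $1/(r_2+5/2)$ in general. As far as we know, the literature contains no level of distribution beyond $1/2$ for any field other than $\mathbb Q$, even for the Gaussian primes.

In this paper we obtain the exponent $5/8$ for every number field.

### 1.2. Notation

Let $F$ be a number field of degree $n$ with ring of integers $\mathcal O$, and put $F_\infty=F\otimes\mathbb R$. Normalize $dx$ so that $\mathcal O$ has covolume one. With $\sigma$ running over the $n$ complex embeddings, set
$$|x|=\max_\sigma|\sigma x|,\qquad \mathrm Nx=\prod_\sigma|\sigma x|,\qquad \underline X=X^{1/n}.$$
Write $x\approx X$ if $|\sigma x|\asymp\underline X$ for every $\sigma$, and $\mathfrak n\sim N$ if $N\le \mathrm N\mathfrak n<2N$. The functions $\Lambda,\tau,\varphi$ are those of von Mangoldt, Dirichlet, and Euler on integral ideals.

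Fix integral representatives of the ideal classes, and a positive integer $e$ divisible by all of them. For each integral ideal $\mathfrak n$, fix $[\mathfrak n]\in\mathcal O$ such that $[\mathfrak n]\approx\mathrm N\mathfrak n$ and $[\mathfrak n]\mathfrak n^{-1}$ is one of the representatives.

Let $X$ be large, $\mathcal L=\log X$, and $z=\exp(\mathcal L^{1/2})$. An ideal is *rough* if all its prime factors have norm greater than $z$. All size parameters are at most $X^{O(1)}$. We write $f\lessapprox g$ if $f\ll X^\varepsilon g$ for every $\varepsilon>0$. The number $0<\eta<10^{-3}$ is fixed.

A *test function* is a smooth function ranging over a family with a common compact support and uniformly bounded derivatives of each order.

### 1.3. Main Results

Following [Ma], a function $\lambda$ on integral ideals is *triply well-factorable of level $Q$* if, for every factorization $Q=Q_1Q_2Q_3$ with $Q_i\ge1$, one can write $\lambda=\lambda_1*\lambda_2*\lambda_3$, where $|\lambda_i|\le1$ and $\lambda_i$ is supported on norms at most $Q_i$.

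**Theorem 1.** *Let $a\in\mathcal O\smallsetminus\{0\}$, let $\Omega\subset F_\infty^\times$ be compact with piecewise smooth boundary, and let $A,\varepsilon>0$. If $\lambda$ is triply well-factorable of level $Q\le X^{5/8-\varepsilon}$, then*
$$\sum_{(\mathfrak q,a)=1}\lambda(\mathfrak q)\sum_{\alpha\in\mathcal O\cap\underline X\Omega}\Lambda(\alpha)\Big(1_{\alpha\equiv a\,(\mathfrak q)}-\frac{1_{(\alpha,\mathfrak q)=1}}{\varphi(\mathfrak q)}\Big)\ll_{F,a,\Omega,A,\varepsilon}\frac X{(\log X)^A}.$$

**Corollary 2.** *If $F$ is imaginary quadratic, the same bound holds with the inner sum taken over $0<\mathrm N\alpha\le X$.*

There is no hypothesis on the degree, the signature, or the class number. For $F=\mathbb Q$ the result is Pascadi's, with a different proof. The constants are ineffective, as usual.

### 1.4. Setup

Let $R=\mathcal L^B$ with $B$ large. For $(\mathfrak q,a)=1$ we subtract the characters of $(\mathcal O/\mathfrak q)^\times$ of small conductor, as Drappeau [Dr] does:
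$$\Delta(\alpha;\mathfrak q)=1_{\alpha\equiv a\,(\mathfrak q)}-\varrho(\alpha;\mathfrak q),\qquad \varrho(\alpha;\mathfrak q)=\frac1{\varphi(\mathfrak q)}\sum_{\mathrm N\,\mathrm{cond}(\chi)\le R}\chi(\alpha)\bar\chi(a).$$

Let $\mathfrak c$ be a class representative and $MN=X$. The variables $\mu$ and $\nu$ range over
$$\mu\in\mathfrak c^{-1},\quad\mu\approx M,\qquad \nu\in\mathfrak c,\quad\nu\approx N.$$
Given coefficients $A_\mu\ll(\mathcal L\tau(\mu\mathfrak c))^{O(1)}$ and $B_\nu\ll(\mathcal L\tau(\nu\mathfrak c^{-1}))^{O(1)}$, put
$$\mathscr B(\mathfrak q)=\sum_\mu\sum_\nu A_\mu B_\nu\,\Delta(\mu\nu;\mathfrak q).$$

**Theorem 3.** *Let $|\lambda_i|\le 1$ be supported on norms at most $Q_i$, where $Q_i\ge1$ and*
$$Q_1\le NX^{-2\eta},\quad N^2Q_2^2Q_3\le X^{1-\eta},\quad N^2Q_2^2Q_3^5\le X^{2-4\eta},\quad NQ_1Q_2Q_3\le X^{1-\eta}.\tag{1.1}$$
*Then, with an exponent $O(1)$ independent of $B$,*
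$$\sum_{(\mathfrak q,a)=1}(\lambda_1*\lambda_2*\lambda_3)(\mathfrak q)\,\mathscr B(\mathfrak q)\ll X\mathcal L^{O(1)}R^{-1/2}.$$

### 1.5. Strategy for the Proof of Theorem 3

For a matrix $m=\begin{pmatrix}x&y\\c&d\end{pmatrix}$ over $F_\infty$ with $c$ invertible, use the coordinates
$$k=\det m,\qquad u=x/c,\qquad c,\qquad s=d/c.$$
Let $\mathscr M$ be the set of $\gamma\in M_2(\mathcal O)$ with $0<|k|\ll\underline K$ for which the ideal $(c,d)$ has norm at most $z^2$. Let $\Gamma_\infty$ be the group of upper unipotent matrices over $\mathcal O$. For coefficients $|\beta(\mathfrak v)|\le1$, define on $\Gamma_\infty\backslash\mathscr M$
$$E_\phi(\gamma)=\sum_{b\in\mathcal O}\phi\Big(\frac{u+b}{\underline L}\Big)\sum_{\substack{\mathfrak v\sim V,\ (\mathfrak v,k)=1\\ \mathfrak v\mid x+bc}}\beta(\mathfrak v).$$

Two applications of Cauchy's inequality, arranged as in [BFI] and [Ma], reduce Theorem 3 to a variance bound.

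**Proposition 4.** *Let $1\le K\le LX^{-\eta}$ and $V\ge1$. Put $T=C^2/V$ and assume that*
$$T_0=\min\{T/V^2,\ TKL^2/V^4\}\ge X^\eta.$$
*If $\phi$ ranges over test functions on $F_\infty^\times$ with $\int\phi\,dx=0$, then*
$$\sum_{\substack{\gamma\in\Gamma_\infty\backslash\mathscr M\\ c\approx C,\ |s|\ll1/\underline V}}\sup_\phi|E_\phi(\gamma)|^2\lessapprox KL^2T\big(L^{-1}+T_0^{-3/8}\big).$$

We prove this without the Kuznetsov formula. The sum is written as a matrix coefficient of two Poincaré series, whose $L^2$-norms are then bounded by counting. Over $\mathbb Q$ this treatment of determinant equations is due to Grimmelt and Merikoski [GM], with antecedents in [SX] and [EM]. Absorbing a sum over levels by the divisor bound also occurs in [Pa2].

Two further points are essential here.

1. A triply well-factorable weight only gives upper bounds for the factors of the modulus. So $K$ may be large, and a saving of $K$ is required. Pascadi meets this difficulty with Watt's large sieve. We keep the sums over the determinant and over the shifts inside one Poincaré series.
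2. A telescoping argument produces weights with integral zero. The contribution of the constant function then cancels, and no singular series has to be computed.

## 2. Lattice Points and Large Sieve

### 2.1. Standard Estimates

Consider a box $\{|\sigma(x-x_0)|\le B_\sigma\}$ and put $\mathscr V=\prod_\sigma B_\sigma$. By subdividing the box, we see that a subset whose nonzero differences have norm $\gg\delta$ has
$$O(1+\mathscr V/\delta)\tag{2.1}$$
elements. This applies to cosets of a fractional ideal $\mathfrak a$, with $\delta=\mathrm N\mathfrak a$. The term $1$ may be omitted when counting nonzero points of $\mathfrak a$ in a box centred at $0$.

A principal ideal has $\ll\mathcal L^{n}$ generators of size $X^{O(1)}$. Hence a nonzero integer of such size has $\lessapprox1$ factorizations into two integers of such size, and
$$\sum_{0<|\alpha|\ll\underline X}\tau(\alpha)^j\ll X\mathcal L^{O_j(1)}.\tag{2.2}$$

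For a test function $\omega$ and $\mu_0\in F_\infty$, Poisson summation gives
$$\sum_{\mu\in\mu_0+\mathfrak a}\omega(\mu/\underline M)=\frac M{\mathrm N\mathfrak a}\int\omega+O_A\big((1+M/\mathrm N\mathfrak a)^{-A}\big).\tag{2.3}$$
This is uniform in $\mathfrak a$, since $\mathfrak a$ can be rescaled to one of finitely many lattices.

We quote two results.

* *Mitsui's theorem* ([Mi]; see [Ka, §1.2]). Let $\mathrm N\mathfrak q\le\mathcal L^B$ and $(b,\mathfrak q)=1$. The sum of $\Lambda(\alpha)$ over $\alpha\equiv b\ (\mathfrak q)$ in a convex set $\mathscr K\subset\{|x|\ll\underline X\}$ is $c_F\operatorname{vol}(\mathscr K)/\varphi(\mathfrak q)+O_{A,B}(X\mathcal L^{-A})$.
* *Weil's bound* (see [BM]). Let $\psi_1,\psi_2$ be additive characters of $\mathcal O/\mathfrak q$, and let $\mathfrak e$ be the divisor of $\mathfrak q$ of largest norm such that both are defined modulo $\mathfrak q\mathfrak e^{-1}$. Then $\sum^*_{b\,(\mathfrak q)}\psi_1(b)\psi_2(\bar b)\lessapprox(\mathrm N\mathfrak q\,\mathrm N\mathfrak e)^{1/2}$.

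### 2.2. Moduli below the Square Root

**Lemma 5.** *If $M,N\ge X^\eta$, then for fixed $j$,*
$$\sum_{\mathrm N\mathfrak q\ll X^{1/2-\eta},\ (\mathfrak q,a)=1}\tau(\mathfrak q)^j|\mathscr B(\mathfrak q)|\ll X\mathcal L^{O(1)}R^{-1/2}.$$

*Proof.* Expand $\Delta$ in characters. Write $\mathfrak q=\mathfrak{fe}$, where the character is induced by a primitive $\chi$ modulo $\mathfrak f$ and $\mathrm N\mathfrak f>R$. Choose $t\in\mathfrak c$ with $(t\mathfrak c^{-1},\mathfrak f)=1$, so that $\chi(\mu\nu)=\chi(\mu t)\chi(\nu/t)$. For fixed $\mathfrak e$, absorb coprimality to $\mathfrak e$ into the coefficients.

The additive characters of $\mathfrak c/\mathfrak{cf}$ with $\mathrm N\mathfrak f\le Y$ are spaced $\gg Y^{-2/n}$ apart. Huxley's large sieve [Hu1] and Gauss sums therefore give
$$\sum_{\mathrm N\mathfrak f\le Y}\ \sideset{}{^*}\sum_{\chi\,(\mathfrak f)}\Big|\sum_\nu B_\nu\chi(\nu/t)\Big|^2\ll(Y^2+N)\sum_\nu|B_\nu|^2,$$
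and likewise for $\mu$. By Cauchy's inequality, the range $\mathfrak f\sim Y$ contributes
$$\ll X\mathcal L^{O(1)}Y^\varepsilon\big(Y^{-1}+M^{-1/2}+N^{-1/2}+YX^{-1/2}\big).$$
Sum over dyadic $R\ll Y\ll X^{1/2-\eta}$. ∎

## 3. Spectral Gap for $\Gamma_0(\mathfrak q)$

Let $G=\mathrm{SL}_2(F_\infty)$ and $\Gamma=\mathrm{SL}_2(\mathcal O)$, with $\operatorname{vol}(\Gamma\backslash G)=1$. Put
$$h(r)=\begin{pmatrix}r&0\\0&1/r\end{pmatrix},\qquad g(v,r,w)=\begin{pmatrix}1&0\\v&1\end{pmatrix}h(r)\begin{pmatrix}1&w\\0&1\end{pmatrix}.$$
In these coordinates $dg=c_G\,\mathrm N(r)^2\,dv\,d^\times r\,dw$ for a constant $c_G$.

The index $I=[\Gamma:\Gamma_0(\mathfrak q)]$ is $\lessapprox\mathrm N\mathfrak q$. We write $\mathbb E$ and $\|\cdot\|$ for the mean and the $L^2$-norm with respect to the probability measure on $\Gamma_0(\mathfrak q)\backslash G$.

**Lemma 6.** *There is an $L^2$-Sobolev norm $\mathcal S$, of order depending only on $F$, such that*
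$$\mathbb E\big[\Phi(g\,h(t)^{-1})\Psi(g)\big]=\mathbb E\Phi\cdot\mathbb E\Psi+O_F\big(t^{-3n/4}\mathcal S(\Phi)\mathcal S(\Psi)\big)$$
*for all $\mathfrak q$, all real $t\ge1$, and all $\Phi,\Psi\in C_c^\infty(\Gamma_0(\mathfrak q)\backslash G)$.*

This is a known consequence of the bounds towards the Ramanujan conjecture. The residual spectrum consists of the constants, the continuous spectrum is tempered, and the cuspidal spectrum satisfies the bound $\theta=7/64$ of Blomer and Brumley [BB]. On the complement of the constants, matrix coefficients thus decay like $t^{-n(1-2\theta)+\varepsilon}$; see [MV, §2.5]. Finally $1-2\theta>3/4$.

## 4. Analysis for the Matrix Sums

Throughout this section $1\le K\le LX^{-\eta}$, $V\ge1$, and $\mathfrak q\ne\mathcal O$. Define
$$\mathscr R(C,V)=\{m:\ u\approx L,\ c\approx C,\ |s|\ll1/\underline V\}.$$
Denote the top and bottom rows of $\gamma$ by $\boldsymbol x$ and $\boldsymbol c$. The set $\mathscr M$ is stable under right multiplication by $\Gamma$.

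**Lemma 7.** *Let $C^2\ge V$. Uniformly in $g\in G$ and in the integral ideal $\mathfrak e$,*
$$\#\{\gamma\in\mathscr M:\ \gamma g\in\mathscr R(C,V),\ \boldsymbol x\equiv0\ (\mathfrak e)\}\lessapprox\frac{KLC^2}{V\,\mathrm N\mathfrak e^2}.$$

**Lemma 8.** *Let $P\ge\mathrm N\mathfrak q+V$ and*
$$\mathscr H=\{g(v,r,w):\ |v|\ll1,\ r\approx\sqrt{PV},\ |w|\ll1/\underline V\}.$$
*Then $\Psi(g)=\#\{\delta\in\Gamma_0(\mathfrak q):g^{-1}\delta\in\mathscr H\}$ satisfies $I\|\Psi\|\lessapprox P$.*

Now take a finite family of pairs $(\theta_i,f_i)$. Each $\theta_i$ is a right $\Gamma_0(\mathfrak q)$-invariant function on $\mathscr M$. Each $f_i(m)$ is a test function of $(u/\underline L,\ c/\underline C,\ s\underline V)\in F_\infty^\times\times F_\infty^\times\times F_\infty$. Put
$$\mathscr S(g)=\sum_i\sum_{\gamma\in\mathscr M}\theta_i(\gamma)f_i(\gamma g).$$

**Lemma 9.** *Let $C^2/V=P_1P_2P_3$ with $P_1,P_2\ge1$ and $P_3\ge\mathrm N\mathfrak q+V$. Then*
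$$\mathscr S(1)-\mathbb E\mathscr S\lessapprox P_2^{5/8}P_3\|\Phi\|,\qquad\Phi(g)=\sum_i\sum_{\gamma g\in\mathscr R_i}|\theta_i(\gamma)|.$$
*Here $\mathscr R_i$ is the part of $\mathscr R(\sqrt{P_1},1)$ where $u$ is within $O(\underline K)$ of the $u$-support of $f_i$.*

*Proof of Lemma 7.* If two bottom rows are not proportional, their determinant is a nonzero integer. The corresponding values of $s$ for $\gamma g$ then differ by an element of norm $\gg C^{-2}$. By (2.1) there are $O(C^2/V)$ values of $s$.

Proportional bottom rows have the form $\xi\boldsymbol c$ with $\xi\in(c,d)^{-1}$ and $|\xi|\ll1$. So each value of $s$ comes from $O(z^2)$ rows.

The determinant lies in $\mathfrak e$ and takes $O(K/\mathrm N\mathfrak e)$ values; in particular $\mathrm N\mathfrak e\ll L$. Given $\boldsymbol c$ and $k$, two top rows differ by $b\boldsymbol c$ with $b\in\mathfrak e(c,d)^{-1}$ and $|b|\ll\underline L$. This leaves $O(z^2L/\mathrm N\mathfrak e)$ choices. ∎

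*Proof of Lemma 8.* Unfolding gives $I\|\Psi\|^2=\sum_\delta\operatorname{vol}(\mathscr H\cap\mathscr H\delta^{-1})$. If $g(v,r,w)\delta=g(v',r',w')$ with both points in $\mathscr H$, then
$$\delta=\begin{pmatrix}\xi-w\delta_{21}&\ w'\xi-w/\xi-ww'\delta_{21}\\ \delta_{21}&1/\xi+w'\delta_{21}\end{pmatrix},\qquad \xi=\frac{r'}r\approx1,\qquad\delta_{21}=(v'-v)rr'.$$
Put $H=\prod_\sigma(1+|\sigma\delta_{21}|/\underline V)$.

For fixed $\delta$, the conditions $|w|\ll1/\underline V$ and $|\delta_{11}+w\delta_{21}|\ll1$ confine $w$ to a set of measure $O(1/VH)$. So the volume is $O(P/H)$.

For fixed $\delta_{21}$, there are $O(1+H/V)$ values of $\delta_{12}$ by (2.1). The product $\delta_{11}\delta_{22}=1+\delta_{12}\delta_{21}$ is nonzero because $\mathfrak q\neq\mathcal O$, so there are $\lessapprox1$ diagonals. Hence
$$I\|\Psi\|^2\lessapprox P\sum_{\delta_{21}\in\mathfrak q,\ |\delta_{21}|\ll\underline{PV}}\Big(\frac1H+\frac1V\Big)\lessapprox P\Big(1+\frac{V+P}{\mathrm N\mathfrak q}\Big)\ll\frac{P^2}{\mathrm N\mathfrak q}.$$
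For the terms $1/H$ we split each factor of $H$ dyadically and used (2.1). ∎

*Proof of Lemma 9.* Put $c_1=\underline{P_1}^{1/2}$, $t=\underline{P_2}^{1/2}$, and $r_1=\underline{P_3V}^{1/2}$, so that $c_1tr_1=\underline C$.

*Step 1: an exact factorization.* Let $m$ have coordinates $(k,u,c,s)$, let $g=g(v,r,w)$, and put $J=1+sv/t^2$. Then $m^*=m\,h(t)g$ has coordinates
$$u^*=u-\frac{kv}{c^2t^2J},\qquad c^*=ctrJ,\qquad s^*=w+\frac s{t^2r^2J}.\tag{4.1}$$

Fix a test function $\omega(s,v,r)$ supported in $|s|,|v|\le1/2$, $r\approx1$, with $c_G\int\omega\,ds\,dv\,d^\times r=1$. Define
$$F_i(m,g)=f_i(m\,h(t)g)\,\mathrm N(J)^2\,\omega(s,v,r/r_1).$$
For fixed $m^*,v,r$, the last formula of (4.1) is a change of variable from $w$ to $s$, with $dw=\mathrm N(trJ)^{-2}ds$. Therefore
$$f_i(m^*)=P_2\int_GF_i\big(m^*g^{-1}h(t)^{-1},g\big)\,dg.\tag{4.2}$$

*Step 2: separation of variables.* By (4.1), and uniformly for $|k|\ll\underline K$, the function $F_i$ is a test function of
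$$(u/\underline L,\ c/c_1,\ s)\quad\text{and}\quad(v,\ r/r_1,\ w\underline V).$$
It is supported in $\mathscr R_i\times\mathscr H$, where $\mathscr H$ is taken with $P=P_3$.

A Fourier series in the second group of variables gives
$$F_i(m,g)=\sum_{j\in\mathbb Z^{3n}}F_{ij}(m)\psi_j(g).$$
Here $\psi_j$ is a fixed cutoff times an exponential, and does not depend on $i$. In the normalized variables, each derivative of $F_{ij}$ is $O_A((1+|j|)^{-A})$.

Right multiplication of $m$ by an element at distance $\epsilon$ from $1$ moves $c/c_1$ and $s$ by $O(\epsilon)$, and $u/\underline L$ by $O(\epsilon\underline K/\underline{LP_1})$. Left multiplication of $g$ moves $v$ and $r/r_1$ by $O(\epsilon)$, and $w\underline V$ by $O(\epsilon/\underline{P_3})$. The corresponding vector fields have coefficients with bounded derivatives in the normalized variables. It follows that
$$\Phi_j(g)=\sum_i\sum_\gamma\theta_i(\gamma)F_{ij}(\gamma g),\qquad\Psi_j(g)=\sum_{\delta\in\Gamma_0(\mathfrak q)}\psi_j(g^{-1}\delta)$$
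satisfy
$$\mathcal S(\Phi_j)\ll(1+|j|)^{-A}\|\Phi\|,\qquad\mathcal S(\Psi_j)\ll(1+|j|)^{O(1)}\|\Psi\|.$$

*Step 3: the spectral gap.* By (4.2),
$$\mathscr S(g_0)=P_2\sum_j\int_G\Phi_j\big(g_0g^{-1}h(t)^{-1}\big)\psi_j(g)\,dg.$$
Folding the integral at $g_0=1$, and separately averaging over $g_0$, we get
$$\mathscr S(1)=P_2I\sum_j\mathbb E\big[\Phi_j(g\,h(t)^{-1})\Psi_j(g)\big],\qquad\mathbb E\mathscr S=P_2I\sum_j\mathbb E\Phi_j\,\mathbb E\Psi_j.$$
Since $t^{-3n/4}=P_2^{-3/8}$, the claim follows from Lemmas 6 and 8. ∎

## 5. Proof of Proposition 4

It suffices to treat a single $\phi$, with a bound that is polynomial in finitely many of its derivatives. All the estimates below have this property.

To see that this suffices, take test functions $\phi_0,\phi_1$ on $F_\infty^\times$, with $\phi_0=1$ on the common support and $\int\phi_1=1$. Fourier inversion and $\int\phi=0$ give
$$\phi=\int\hat\phi(\xi)\Big(\phi_0e_\xi-\phi_1\int\phi_0e_\xi\Big)d\xi,\qquad e_\xi(x)=\exp(2\pi i\operatorname{Tr}\xi x).$$
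The functions in parentheses have integral zero and do not depend on $\phi$. Since $\hat\phi$ decays rapidly and uniformly, Minkowski's inequality removes the supremum.

Majorize the ranges of $c$ and $s$ by a test function $W(c/\underline C,s\underline V)\ge0$. Open the square and unfold one of the sums over $b$. We obtain
$$\sum_{\mathfrak v,\mathfrak v'\sim V}\beta(\mathfrak v)\bar\beta(\mathfrak v')\sum_{|\ell|\ll\underline L}\ \sum_{\gamma\in\mathscr M}\theta_\ell(\gamma)f_\ell(\gamma),$$
where $\ell\in\mathcal O$ and
$$\theta_\ell=1_{(\mathfrak{vv}',k)=1}\,1_{\mathfrak v\mid x}\,1_{\mathfrak v'\mid x+\ell c},\qquad f_\ell=W\cdot\phi(u/\underline L)\,\bar\phi((u+\ell)/\underline L).$$
The terms with $\ell=0$ give $\lessapprox KLT$, by Lemma 7 and the divisor bound.

For each pair $\mathfrak v,\mathfrak v'$ we apply Lemma 9 to the whole family $\ell\ne0$, with
$$\mathfrak q=2\mathfrak{vv}',\qquad P_1=1+\frac{V^2}{KL^2},\qquad P_3\asymp V^2,\qquad P_2=\frac T{P_1P_3}\asymp T_0.$$

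### 5.1. Treating the Mean

Write $\mathfrak d=(\mathfrak v,\mathfrak v')$ and $\mathfrak m=\mathfrak v\cap\mathfrak v'$. A mean over $\Gamma_0(\mathfrak q)\backslash G$ is computed in two stages. First average $\theta_\ell(\gamma\delta)$ over $\delta\in\Gamma/\Gamma_0(\mathfrak q)$, then integrate over $g\in\Gamma\backslash G$.

The first column of $\delta$ is uniformly distributed in $\mathbb P^1(\mathcal O/\mathfrak m)$. If $(\mathfrak m,k)=1$, so is the first column of $\gamma\delta$. The conditions in $\theta_\ell$ require this point to be $(0:1)$ modulo $\mathfrak v$ and $(-\ell:1)$ modulo $\mathfrak v'$. So the first average equals
$$\frac{1_{(\mathfrak m,k)=1}\,1_{\mathfrak d\mid\ell}}{|\mathbb P^1(\mathcal O/\mathfrak m)|}\le\frac{1_{\mathfrak d\mid\ell}}{\mathrm N\mathfrak m}.\tag{5.1}$$

Because $\int\phi=0$, formula (2.3) gives
$$\sum_{\ell\in\mathfrak d\smallsetminus\{0\}}\bar\phi((u+\ell)/\underline L)\ll1.$$
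By Lemma 7, the means therefore contribute
$$\lessapprox KLT\sum_{\mathfrak v,\mathfrak v'}\mathrm N\mathfrak m^{-1}\lessapprox KLT.$$

### 5.2. Treating the Norm

Put $Z=KL^2P_1$, so that $Z\ge\max(L^2,V^2)$. We claim that
$$\sum_{\mathfrak v,\mathfrak v'}\|\Phi\|^2\lessapprox\frac{Z^2}{V^2}+\frac{ZL}V+Z\ll\frac{Z^2}{V^2}.\tag{5.2}$$
Given this, Cauchy's inequality shows that the errors from Lemma 9 total
$$\lessapprox P_2^{5/8}P_3Z=KL^2TP_2^{-3/8},$$
which proves the proposition.

We prove (5.2) for each $g\in\Gamma\backslash G$, after averaging over $\delta$. Expanding $\Phi^2$ gives pairs $(\gamma_1,\ell_1),(\gamma_2,\ell_2)$. Let $\gamma_i'$ have rows $\boldsymbol x_i'=\boldsymbol x_i+\ell_i\boldsymbol c_i$ and $\boldsymbol c_i$. Both $\gamma_ig$ and $\gamma_i'g$ lie in $\mathscr R(\sqrt{P_1},1)$. Put
$$D=\det(\boldsymbol x_1,\boldsymbol x_2),\qquad D'=\det(\boldsymbol x'_1,\boldsymbol x'_2).$$

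By (5.1), the average of $\theta_{\ell_1}(\gamma_1\delta)\theta_{\ell_2}(\gamma_2\delta)$ is at most $1/\mathrm N\mathfrak m$. It vanishes unless
$$\mathfrak d\mid(\ell_1,\ell_2),\qquad\mathfrak v\mid D,\qquad\mathfrak v'\mid D'.$$
Indeed, two rows that annihilate the same primitive column have determinant zero. We distinguish three cases.

*Case 1: $DD'\ne0$.* The sum over $\mathfrak v,\mathfrak v'$ is $\lessapprox\mathrm N(\ell_1,\ell_2)/V^2$ by the divisor bound. The norms of the ideals $(\ell_1,\ell_2)$ sum to $\lessapprox L^2$. By Lemma 7 there are $\lessapprox(KLP_1)^2$ pairs $\gamma_1,\gamma_2$. The total is $\lessapprox Z^2/V^2$.

For the other two cases we need
$$\#\{(\gamma_1,\gamma_2):D=0\}\lessapprox KLP_1=Z/L.\tag{5.3}$$
Let $\mathfrak e$ be the ideal generated by the entries of $\boldsymbol x_1$. If $D=0$, then $\boldsymbol x_2=\xi\boldsymbol x_1$ with $\xi\in\mathfrak e^{-1}$. The first entries of $\boldsymbol x_1g$ and $\boldsymbol x_2g$ are both $\approx L\sqrt{P_1}$, so $|\xi|\ll1$. Thus there are $O(\mathrm N\mathfrak e)$ choices of $\boldsymbol x_2$.

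For any matrix we have $s-y/x=k/(c^2u)$. So $\boldsymbol x_2$ determines the coordinate $s$ of $\gamma_2g$ to within $O(\underline K/\underline{LP_1})=O(1/\underline{P_1})$. As in the proof of Lemma 7, this leaves $\lessapprox1$ choices of $\boldsymbol c_2$. Lemma 7 now bounds the left side of (5.3) by
$$\lessapprox\sum_{\mathrm N\mathfrak e\ll K}\mathrm N\mathfrak e\cdot\frac{KLP_1}{\mathrm N\mathfrak e^2}\lessapprox KLP_1.$$

*Case 2: exactly one of $D,D'$ vanishes.* By the symmetry $(\gamma,\ell)\mapsto(\gamma',-\ell)$, we may assume $D=0$. The sum over $\mathfrak v$ and over $\mathfrak v'\mid D'$ is $\lessapprox1/V$. There are $O(L^2)$ pairs $\ell_1,\ell_2$, so (5.3) gives $\lessapprox ZL/V$.

*Case 3: $D=D'=0$.* Since $\gamma_2$ is nonsingular, $\ell_2$ is determined by $\gamma_1,\gamma_2,\ell_1$. The sum over $\mathfrak v,\mathfrak v'$ is $\lessapprox1$, so (5.3) gives $\lessapprox Z$.

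This proves (5.2). ∎

## 6. Reductions for the Dispersion

We begin the proof of Theorem 3. We may assume that the $\lambda_i$ are supported on ideals prime to $a$. In this section, *negligible* means $O_A(X\mathcal L^{-A})$ for every $A$.

As in [Zh] and [Ma], we first move the small primes into one factor of the modulus $\mathfrak q_1\mathfrak q_2\mathfrak q_3$. Write $\mathfrak q_2=\mathfrak f_2\mathfrak u$ and $\mathfrak q_3=\mathfrak f_3\mathfrak v$, where $\mathfrak u$ and $\mathfrak v$ are the rough parts.

Let $\mathfrak f$ run over ideals of norm greater than $\exp(\mathcal L^{3/4})$ with trivial rough part. Rankin's method gives
$$\sum_{\mathfrak f}\frac{\tau(\mathfrak f)^j}{\mathrm N\mathfrak f}\ll\mathcal L^{O(1)}\exp(-\mathcal L^{1/4}).$$
In particular, the number of $\alpha$ for which $\alpha-a$ has such a divisor is negligible. By Cauchy's inequality, (2.2), and $\varrho\ll R^2/\varphi(\mathfrak q)$, we may therefore assume
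$$\mathrm N(\mathfrak f_2\mathfrak f_3)\le\exp(\mathcal L^{3/4}).\tag{6.1}$$

Put $\iota=(\mathfrak q_1,\mathfrak f_2,\mathfrak f_3)$, $\mathfrak s=\mathfrak q_1\mathfrak f_2\mathfrak f_3$, and $\mathfrak r=\mathfrak{uv}$. Restrict dyadically to $\mathfrak s\sim S$, $\mathfrak u\sim U$, $\mathfrak v\sim V$, and set $K=N/S$. Then
$$K\ge X^\eta,\qquad U\le Q_2,\qquad V\le Q_3,\qquad X^{1/2-\eta}\le SUV\le MX^{-\eta}.\tag{6.2}$$
The lower bound for $SUV$ may be assumed, since otherwise Lemma 5 applies directly.

Next, write
$$\Delta(\alpha;\mathfrak{sr})=\Big(1_{\mathfrak{sr}\mid\alpha-a}-\frac{1_{\mathfrak s\mid\alpha-a}}{\mathrm N\mathfrak r}\Big)+\frac{\Delta(\alpha;\mathfrak s)}{\mathrm N\mathfrak r}+\Big(\frac{\varrho(\alpha;\mathfrak s)}{\mathrm N\mathfrak r}-\varrho(\alpha;\mathfrak{sr})\Big).$$
Lemma 5 handles the second term.

As $\mathfrak r$ is rough and $R<z$, the same primitive characters occur in both parts of the third term. That term is thus
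$$\ll\frac{R^2}{\varphi(\mathfrak{sr})}\Big(\frac{\mathcal L}z+1_{(\alpha,\mathfrak r)\ne1}\Big).$$
Since $\alpha$ has $O(\mathcal L)$ prime factors, its contribution is negligible.

For each $\iota$ define
$$\kappa(\mathfrak r)=\sum_{\mathfrak{uv}=\mathfrak r}\lambda_2(\mathfrak f_2\mathfrak u)\lambda_3(\mathfrak f_3\mathfrak v),\qquad\kappa_0=\sum_{\mathfrak r}\frac{\kappa(\mathfrak r)}{\mathrm N\mathfrak r},\qquad Y(\alpha)=\sum_{\mathfrak{sr}\mid\alpha-a}\kappa(\mathfrak r),$$
with $\mathfrak u\sim U$ and $\mathfrak v\sim V$ rough. It remains to show that
$$\mathscr T=\sum_\iota\Big|\sum_{\mathfrak s\mid\mu\nu-a}A_\mu B_\nu\big(Y(\mu\nu)-\kappa_0\big)\Big|$$
is negligible.

## 7. Proof of Theorem 3

Let $\omega\ge0$ be a test function on $F_\infty^\times$ that majorizes the range of $\mu/\underline M$. Cauchy's inequality gives $\mathscr T^2\ll\mathcal L^{O(1)}SM\mathscr D$, where
$$\mathscr D=\sum_\iota\sum_{\mu\in\mathfrak c^{-1}}\omega(\mu/\underline M)\Big|\sum_{\nu:\ \mathfrak s\mid\mu\nu-a}B_\nu\big(Y(\mu\nu)-\kappa_0\big)\Big|^2.$$
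Since $SMK=X$, we must prove that $\mathscr D\ll_AXK\mathcal L^{-A}$.

### 7.1. Removing Common Factors

Open the square and put $\mathfrak n_i=\nu_i\mathfrak c^{-1}$. A triple $(\iota,\nu_1,\nu_2)$ occurs only if $(\mathfrak n_i,\mathfrak s)=1$ and
$$\mathfrak k=(\nu_1-\nu_2)(\mathfrak{sc})^{-1}$$
is integral. There are $O(N^2\mathcal L^2)$ such triples. For each of them, $\mu$ runs over one class modulo $\mathfrak{sc}^{-1}$ and takes $\asymp M/S$ values.

Given $\iota,\mu,\nu_1$, there are $O(K)$ values of $\nu_2$. By symmetry and (2.2),
$$\sum_{\iota,\nu_1,\nu_2,\mu}\big(\tau(\mathfrak n_1)\tau(\mathfrak n_2)\tau(\mu\nu_1-a)\tau(\mu\nu_2-a)\big)^j\ll XK\mathcal L^{O(1)}.\tag{7.1}$$
By Cauchy's inequality, any set of $\ll XK\mathcal L^{O(1)}/z$ quadruples may therefore be ignored. We use this twice.

First, discard the triples with $\nu_1=\nu_2$ or $\mathrm N(\mathfrak n_1,\mathfrak n_2)>z$. Their number is
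$$\ll S\mathcal L^2\Big(N+\sum_{\mathrm N\mathfrak g>z}\frac{NK}{\mathrm N\mathfrak g^2}\Big)\ll\frac{N^2\mathcal L^2}z.$$
Call the remaining triples *good*.

Second, in the product $Y(\mu\nu_1)\bar Y(\mu\nu_2)$ replace the first factor by $Y^*(\mu\nu_1)$, defined with the extra condition $(\mathfrak r,\mathfrak k)=1$. The two differ only if $\mathfrak{sp}\mid\mu\nu_1-a$ for some rough prime $\mathfrak p\mid\mathfrak k$. Since $\mathrm N(\mathfrak{sp})\ll N\le M$, this affects a proportion $O(\mathcal L/z)$ of the $\mu$.

### 7.2. Cancelling the Main Terms

Fix a good triple. For $M'\ge M$ define the average
$$\langle f\rangle_{M'}=\frac{\mathrm N\mathfrak s}{M'\int\omega}\sum_{\mu:\ \mathfrak s\mid\mu\nu_1-a}\omega(\mu/\underline{M'})f(\mu).$$

The congruence $\mathfrak{sr}\mid\mu\nu_i-a$ defines one class modulo $\mathfrak{src}^{-1}$ if $(\mathfrak r,\mathfrak n_i)=1$, and has no solution otherwise. For rough $\mathfrak r$, dropping this coprimality condition from $\sum\kappa(\mathfrak r)/\mathrm N\mathfrak r$ costs $O(\mathcal L^{O(1)}/z)$. Up to errors of this size, (2.3) and (6.2) give
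$$\langle1\rangle_M=1,\qquad\langle Y(\mu\nu_i)\rangle_M=\kappa_0.$$

In $Y^*(\mu\nu_1)\bar Y(\mu\nu_2)$ the two moduli $\mathfrak r_1,\mathfrak r_2$ are coprime, since a common prime would divide $\mathfrak k$. Choose $M_\infty=2^jM\asymp X^3$. With the same error, (2.3) gives
$$\langle Y^*\bar Y\rangle_{M_\infty}=|\kappa_0|^2.$$

The four main terms in $\mathscr D$ cancel, and the errors are admissible by (7.1). What remains is $\langle Y^*\bar Y\rangle_M-\langle Y^*\bar Y\rangle_{M_\infty}$. We telescope this dyadically, using
$$\omega^\circ(x)=\omega(x)-\tfrac12\omega(2^{-1/n}x),\qquad\int\omega^\circ=0.$$
It now suffices to prove that, for $M\le M'\le M_\infty$,
$$\sum_{\text{good}}\Big|\sum_\mu\omega^\circ(\mu/\underline{M'})\,Y^*(\mu\nu_1)\bar Y(\mu\nu_2)\Big|\lessapprox\frac{M'N^2}S\,X^{-\eta/16}.\tag{7.2}$$

### 7.3. Application of Proposition 4

Open $Y^*$ as a sum over $\mathfrak u,\mathfrak v$ and $\bar Y$ as a sum over $\mathfrak r$. Move $\mathfrak u$ and $\mathfrak r$ outside the absolute value. If the congruences
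$$\mathfrak{su}\mid\mu\nu_1-a,\qquad\mathfrak{sr}\mid\mu\nu_2-a$$
are solvable, then $(\mathfrak u,\mathfrak r)=(\mathfrak u,\mathfrak n_1)=(\mathfrak r,\mathfrak n_2)=1$, and they define one class modulo $\mathfrak{surc}^{-1}$.

Put $s_0=[\mathfrak s]$, $u_0=[\mathfrak u]$, $r_0=[\mathfrak r]$, and split this class into $O(1)$ classes modulo $s_0u_0r_0$. To $\mu$ in one of them attach the integral matrix
$$\gamma=e^2\begin{pmatrix}\dfrac{\mu\nu_1-a}{s_0u_0}&\dfrac{\mu\nu_2-a}{s_0r_0}\\[2mm] \nu_1r_0&\nu_2u_0\end{pmatrix},\qquad k=\det\gamma=\frac{e^4a(\nu_1-\nu_2)}{s_0}.$$
We have $0<|k|\ll\underline K$. The bottom row generates $(\mathfrak n_1,\mathfrak n_2)$ up to a bounded factor. Hence $\gamma\in\mathscr M$.

Replacing $\mu$ by $\mu+bs_0u_0r_0$ adds $b$ times the bottom row to the top row. So the class of $\mu$ corresponds to the coset $\Gamma_\infty\gamma$.

Set
$$C=NUV,\qquad T=C^2/V=N^2U^2V,\qquad L=\frac{M'}{SU^2V}.$$
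Then $c\approx C$, $|d/c|\ll1/\underline V$, and $u=(\mu-a/\nu_1)/(s_0u_0r_0)$. Thus $\omega^\circ(\mu/\underline{M'})=\phi(u/\underline L)$ for a test function $\phi$ on $F_\infty^\times$ with integral zero.

Rough ideals are prime to $ea$. So the conditions $\mathfrak{suv}\mid\mu\nu_1-a$ and $(\mathfrak v,\mathfrak k)=1$ become $\mathfrak v\mid x$ and $(\mathfrak v,k)=1$. The sum over $\mu$ and $\mathfrak v$ is therefore exactly $E_\phi(\gamma)$, with $\beta(\mathfrak v)=\lambda_3(\mathfrak f_3\mathfrak v)$ on rough $\mathfrak v$. By (6.1) there are $\lessapprox1$ such sequences $\beta$.

The number of outer tuples $(\iota,\nu_1,\nu_2,\mathfrak u,\mathfrak r)$ is $\lessapprox T$. Each coset arises from $\lessapprox1$ of them, because the bottom row determines $\nu_1,r_0,\nu_2,u_0$ in $\lessapprox1$ ways, and then $k$ determines $s_0$.

We check the hypotheses of Proposition 4. Note that $TL=M'N^2/S\ge XK$. By (1.1),
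$$L\ge\frac{XK}T\ge KX^\eta,\qquad\frac{TKL^2}{V^4}\ge\frac{K^3X^2}{N^2U^2V^5}\ge K^3.$$
Also $K^2(SUV)^2=N^2U^2V^2\le X^{2-4\eta}/V^3$. With (6.2) this gives $K^2\le X^{1-2\eta}/V^3$, and hence
$$\frac T{V^2}=\frac{K^2(SUV)^2}{V^3}\ge K^4.$$
So $T_0\ge K^3$.

By Cauchy's inequality and Proposition 4, the left side of (7.2) is
$$\lessapprox TL\big(K/L+KT_0^{-3/8}\big)^{1/2}\ll TL\big(X^{-\eta}+K^{-1/8}\big)^{1/2}.$$
Since $K\ge X^\eta$, this proves (7.2) and Theorem 3. ∎

## 8. Proof of Theorem 1 and Corollary 2

Choose $\eta\le\varepsilon/4$. A triply well-factorable function remains so at any larger level. We may therefore take $Q=X^{5/8-4\eta}$.

Replace $1_\Omega$ by a smooth function $W$ that differs from it only within $\mathcal L^{-B_0}$ of the boundary, and has $j$-th derivatives $O(\mathcal L^{jB_0})$. By Cauchy's inequality and (2.2), the error is admissible for large $B_0$.

By Mitsui's theorem, applied on small cubes, the nonprincipal characters in $\varrho$ contribute $O_{A,B}(X\mathcal L^{-A})$. It remains to bound
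$$\sum_{(\mathfrak q,a)=1}\lambda(\mathfrak q)\sum_\alpha\Lambda(\alpha)W(\alpha/\underline X)\Delta(\alpha;\mathfrak q).$$

Apply Heath-Brown's identity [HB] of order four to $\zeta_F$, followed by a smooth dyadic partition. Then $\Lambda$ becomes a combination of $\mathcal L^{O(1)}$ convolutions of at most eight functions on ideals. These are $O(\mathcal L)$ and are supported on norms $\asymp N_i$, with $\prod N_i\asymp X$. Each factor with $N_i>X^{1/3}$ is a smooth function of the norm.

### 8.1. Bilinear Terms

Suppose that some subproduct $N$ of the $N_i$ lies in $[X^{2\eta},X^{7/20}]$. Let $\mathfrak n$ be the corresponding divisor of $\alpha$. Fix its ideal class, and put $\nu=[\mathfrak n]$ and $\mu=\alpha/\nu$. Fourier inversion on $F_\infty^\times$ separates $\mu$ and $\nu$ in $W$, at the cost of a factor $\mathcal L^{O(B_0)}$.

Factor $\lambda$ with
$$Q_1=NX^{-2\eta},\qquad Q_2=X^{3/8-\eta}/N,\qquad Q_3=X^{1/4-\eta}.$$
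These satisfy (1.1). Theorem 3 gives the required bound once $B$ is large in terms of $A$ and $B_0$.

### 8.2. One or Two Smooth Variables

Suppose that there is no such subproduct. Then the $N_i$ below $X^{2\eta}$ have product less than $X^{2\eta}$. The others exceed $X^{7/20}$, so there are one or two of them, and they are smooth.

Let $\mathfrak n$ be the product of the short variables. Fix $\mathfrak n$ and $\mathfrak q$. We may assume they are coprime, since otherwise $\Delta$ vanishes.

By Möbius inversion, $\varphi(\mathfrak q)\varrho(\,\cdot\,;\mathfrak q)$ is a combination of $\lessapprox1$ indicators of residue classes, with bounded coefficients. Moreover, $\Delta$ has mean zero on $\mathfrak n$. If there is one smooth variable, (2.3) therefore bounds the sum over $\alpha\in\mathfrak n$ by $\lessapprox1$. The total is $\lessapprox X^{2\eta}Q$.

Now let there be two smooth variables, of lengths $M_1,M_2\ll X^{13/20}$. Fix their ideal classes and use a smooth partition of unity for the action of $\mathcal O^\times$. The inner sum takes the form
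$$\sum_{\mu_1\in\mathfrak a_1}\sum_{\mu_2\in\mathfrak a_2}w(\mu_1/\underline{M_1},\ \mu_2/\underline{M_2})\,\Delta([\mathfrak n]\mu_1\mu_2;\mathfrak q).$$
Here the $\mathfrak a_i$ lie in a fixed finite set, $[\mathfrak n]\mathfrak a_1\mathfrak a_2=\mathfrak n$, and $w$ is a test function up to powers of $\mathcal L$.

By (2.3) in each variable, the part coming from $\varrho$ equals its mean value up to an error $\lessapprox(M_1+M_2)/\mathrm N\mathfrak q$. For the congruence, apply Poisson summation modulo $\mathfrak q$ in both variables. The zero frequency cancels this mean value.

The other frequencies give Kloosterman sums, with weight $\lessapprox M_1M_2/\mathrm N\mathfrak q^2$. For a given $\mathfrak e$ in Weil's bound, the number of nonzero frequency pairs that are not negligible is
$$\lessapprox\frac1{\mathrm N\mathfrak e}\Big(\frac{\mathrm N\mathfrak q^2}{M_1M_2}+\frac{\mathrm N\mathfrak q}{M_1}+\frac{\mathrm N\mathfrak q}{M_2}\Big).$$
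So the inner sum is $\lessapprox\mathrm N\mathfrak q^{1/2}+(M_1+M_2)\mathrm N\mathfrak q^{-1/2}$. Summing over $\mathfrak n$ and $\mathfrak q$ gives
$$\lessapprox X^{2\eta}\big(Q^{3/2}+X^{13/20}Q^{1/2}\big)\ll X^{77/80}.$$
This completes the proof of Theorem 1. ∎

For Corollary 2, apply Theorem 1 with $\varepsilon/2$ to the dyadic annuli in $X\mathcal L^{-B}<\mathrm N\alpha\le X$. For large $B$, the remaining $\alpha\neq a$ are admissible by (2.2), and $\alpha=a$ contributes $O(Q)$. ∎
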